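# Constant-rate local decoding with $2^{O(\sqrt{\log n})}$ queries, up to list-decoding capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit binary locally correctable codes of rate arbitrarily close to 1 that correct a constant fraction of errors with $2^{O(\sqrt{\log n})}$ queries. The best previous bound, at any constant rate, was $2^{O(\sqrt{\log n\log\log n})}$. We also construct explicit capacity-achieving locally list-decodable codes with constant alphabet size, constant list size and $2^{O(\sqrt{\log n})}$ queries. Previous constructions needed $n^{\Omega(1)}$ queries with constant list size, or about $2^{(\log n)^{3/4}}$ queries with growing list size. Finally, we show that local list decoding at capacity reduces to high-rate local correction with overhead $(\log n)^{O(\log\log n)}$.

## 1. Introduction

Guo and Kopparty [GK14] showed that lifted Reed–Solomon codes, one of the first high-rate families with local decoders, can be locally list-decoded up to the Johnson radius. Two questions lie behind that work. How few queries suffice to decode a high-rate code? And how many more are needed to list-decode up to the information-theoretic limit? We improve the known answers to both.

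**Definitions.** A code is *locally correctable* from a $\delta$ fraction of errors with $t$ queries if a randomized algorithm, given $i$ and a word $\delta$-close to a codeword $c$, reads at most $t$ symbols and outputs $c_i$ with probability at least $2/3$. A linear locally correctable code is also locally decodable, by systematic encoding.

A word $c$ is *$\rho$-close* to a sequence of lists $(S_i)$ if $c_i\notin S_i$ for at most a $\rho$ fraction of the positions. A code is *$(\rho,\ell,L)$-list-recoverable* if at most $L$ codewords are $\rho$-close to any lists of size at most $\ell$.

The code is *locally* $(\rho,\ell,L)$-list-recoverable with $t$ queries if a randomized algorithm outputs at most $L$ randomized oracle procedures with the following property. With probability at least $2/3$, for every $\rho$-close codeword $c$, one of the procedures outputs $c_i$ with probability at least $2/3$ on every input $i$. The algorithm and each procedure read at most $t$ lists. Local list decoding is the case $\ell=1$.

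*Explicit* means that a generator matrix is computable in deterministic polynomial time. Logarithms are to base 2.

### Previous results

Kopparty, Meir, Ron-Zewi and Saraf [KMRS17] used multiplicity codes [KSY14] to obtain high-rate locally correctable codes with $2^{O(\sqrt{\log n\log\log n})}$ queries. To our knowledge this has remained the best bound over constant alphabets, even for local decoding at an arbitrarily small constant rate. The known lower bound is roughly logarithmic [KT00].

Hemenway, Ron-Zewi and Wootters [HRW17] gave the first capacity-achieving locally list-decodable codes. The best bounds we know are due to Kopparty, Ron-Zewi, Saraf and Wootters [KRSW18]; see also [FRW26].

| Task, constant alphabet | Source | Queries | List size |
|---|---|---|---|
| Unique decoding, rate $1-\varepsilon$ | [KMRS17] | $2^{O(\sqrt{\log n\log\log n})}$ | 1 |
| | **Theorem 1** | $2^{O(\sqrt{\log n})}$ | 1 |
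| List decoding at capacity | [KRSW18] | $n^{\beta}$, any fixed $\beta>0$ | $O(1)$ |
| | [KRSW18] | $2^{O((\log n)^{3/4}(\log\log n)^{1/4})}$ | $2^{O(\sqrt{\log n\log\log n})}$ |
| | **Theorem 2** | $2^{O(\sqrt{\log n})}$ | $O(1)$ |

Several recent advances concern other regimes. Yankovitz [Yan25] obtains constant rate with polylogarithmically many queries, to symbols of $n^{\beta}$ bits. Dikstein, Hopkins, Impagliazzo and Pitassi [DHIP26] obtain constant rate with polylogarithmic decoders for *approximate* list decoding. Ball, Podolskii and Prior [BPP26] improve three-query codes, whose length remains superpolynomial.

### New results

**Theorem 1.** For every $\varepsilon>0$ there is $\delta>0$ such that, for all large $n$, there is an explicit binary linear code of length $n$ and rate at least $1-\varepsilon$ that is locally correctable from a $\delta$ fraction of errors with $2^{O(\sqrt{\log n})}$ queries and time.

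**Theorem 2.** Fix $R,\varepsilon>0$ with $R+\varepsilon<1$, and fix $\ell\ge1$. There is an explicit infinite family of $\mathbb F_2$-linear codes of rate at least $R$, over an alphabet of constant size, that are locally $(1-R-\varepsilon,\ell,O(1))$-list-recoverable with $2^{O(\sqrt{\log n})}$ queries and time. Here $n$ is the block length.

**Theorem 3.** Let $t(n)$ be nondecreasing. Suppose that for every $\varepsilon>0$ and all large $n$ there are binary linear codes of length $n$ and rate at least $1-\varepsilon$, locally correctable from a constant fraction of errors with $O(t(n))$ queries. Then codes with the rate, radius, alphabet size and list size of Theorem 2 exist with query complexity
$$t(O(n))\cdot(\log n)^{O(\log\log n)}.$$

Theorem 3 uses random graphs, and we do not claim that it is explicit. We do not settle whether constant rate is possible with polylogarithmically many queries.

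### Ideas and credit

A symbol of a high-rate $m$-variate multiplicity code is a Taylor polynomial with $m^{\Theta(m)}$ coefficients. Reading these coefficients causes the $\log\log n$ in [KMRS17]. We find a subspace of almost full dimension on which such a polynomial can be evaluated anywhere from only $2^{O(m)}$ coefficients. We run a Fourier-type transform down a tower of fields and require its few atypical intermediate values to be zero.

That non-rigidity yields high-rate local codes is an idea of Dvir [Dvi11]. Our concentration argument follows non-rigidity proofs for Kronecker powers [AW17, Alm21, Kiv21]. Evaluating polynomials through subfields and multiplicities appears in [BGKM22].

For list decoding we start from the tensor-product approach of [GGR11, HRW17], but track the *dimension* of the space of candidates. We alternate a step that squares the block length with a step that restores this dimension, using checks on the stars of a graph. Lemma 4.2(a) is close in spirit to an argument of Hemenway and Wootters [HW15].

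## 2. A smooth code of rate $1-o(1)$

A random subset $S$ of a finite set $X$ is *$t$-smooth* if always $|S|\le t$, and $\Pr[i\in S]\le t/|X|$ for every $i$. Smoothness parameters add under unions. A linear code is *$t$-smooth* if for each coordinate $i$ there is a $t$-smooth random set $S$ such that, on the code, $c_i$ is always a linear function of $c|_S$.

In this section $F$ is a finite field of characteristic 2. Let $P(d)$ be the space of $m$-variate polynomials over $F$ of total degree less than $d$. Write $(Y)$ for the ideal $(Y_1,\dots,Y_m)$. The *$s$-jet* of $f$ at $x$ is
$$J_x^sf=f(x+Y)\bmod (Y)^s\ \in P(s).$$

Two families of linear functionals are *$K$-equivalent* on a space $V$ if there is a bipartite graph between them, of maximum degree at most $K$, such that on $V$ every functional is a linear combination of its neighbours. Equivalences pass to subspaces. They compose, with the parameters $K$ multiplying.

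We will use the bound
$$\sum_{j\le xm}\binom mj\le e^{2m\sqrt x}\qquad(x>0).\tag{1}$$
For $x\le1$ it follows from the usual bound $(e/x)^{xm}$. For $x>1$ it is trivial.

### 2.1 Making Taylor expansion sparse

Let $\mathbb F_q\subseteq F$ and $d=m(q+4)$. Put
$$\varphi(Z)=Z+Z^q+Z^{q^2}+\cdots.$$
This power series is the compositional inverse of $Z^q+Z$. We apply it to vectors coordinatewise. For $g\in P(qd)$ and $a\in\mathbb F_q^m$, define
$$g_a=g(a+\varphi(Y))\bmod (Y)^d.$$

**Lemma 2.1.** There is a subspace of $P(qd)$, of codimension at most
$$O(\log^2q)\,e^{-2\sqrt m}(eq^2)^m,$$
on which the coefficients of $g$ and the coefficients of all the $g_a$ are $K$-equivalent, where
$$\log K=O\big(m\log^2q\,(q^{-1/4}+m^{-1/8})\big).$$
The implied constants are absolute.

*Proof.* Let $\Omega=\mathbb N\times\{0,\dots,q-1\}$, and give $(c,b)$ weight $c$. Let $\Delta\subset\Omega^m$ consist of the tuples of total weight less than $d$. Identify the exponent $qc+b$ with $(c,b)$. The coefficients of $g$ then form a vector in $F^\Delta$. So do the coefficients of all the $g_a$, if we use $b$ to label an element of $\mathbb F_q$.

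A *layer* is a linear map on arrays indexed by $\Omega$. It is specified by disjoint pairs (source, target), and it adds a multiple of each source entry to its target entry. It is *downward* if no target is heavier than its source, and *upward* if no target is lighter.

Let $G^{[m]}$ be the principal submatrix of $G^{\otimes m}$ on $\Delta$. For downward $G$, this is the action of $G^{\otimes m}$ on the invariant subspace $F^\Delta$. For upward $G$, it is the action on the quotient that discards the indices outside $\Delta$. A layer is an involution in characteristic 2, so in both cases $G^{[m]}$ is an involution.

**Step 1: factor the univariate map into layers.** There are three stages.

*(A) Rewrite the polynomial in the basis $X^bY^c$, where $Y=X^q+X$.* Pad the coefficient array to length $q2^{\lceil\log d\rceil}$. For the powers of two $k<d$, in decreasing order, cut the array into blocks of length $2qk$. Divide each block by $Y^k=X^{qk}+X^k$, leaving the remainder in its lower half and the quotient in its upper half.

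Long division adds entry $p$ of a block to entry $p-(q-1)k$. It does so first for $(2q-1)k\le p<2qk$, and then for $qk\le p<(2q-1)k$. These are two downward layers whose sources have weight at least $k$.

*(B) Regard $X,Y$ as independent and substitute $X\mapsto X+\varphi(Y)$.* This is the composition of the substitutions $X\mapsto X+Y^{q^j}$. Since $(X+Z)^{2^i}=X^{2^i}+Z^{2^i}$, each substitution is a product of $\log q$ layers. The $i$-th has as sources the $(c,b)$ with bit $i$ of $b$ set, and the corresponding target is $(c+2^iq^j,\,b-2^i)$.

So there is one upward layer for each power of two $k=2^iq^j$, and its targets have weight at least $k$. The layers with $k\ge d$ can be omitted.

*(C) For each $c$, evaluate a polynomial in $X$ of degree less than $q$ on $\mathbb F_q$.* We use the additive FFT of Gao and Mateer [GM10]. To evaluate $p$ of degree less than $2^\kappa$ on a $\kappa$-dimensional $\mathbb F_2$-subspace $W$, first rescale the variable so that $1\in W$. Write
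$$p=p_0(X^2+X)+Xp_1(X^2+X),$$
using at most $2\kappa$ layers as in (A). Recursively evaluate $p_0$ and $p_1$, in parallel, on the $(\kappa-1)$-dimensional space $\{a^2+a:a\in W\}$. Two more layers give $p(a)=p_0+ap_1$ and $p(a+1)=p(a)+p_1$.

This stage uses $O(\log^2q)$ layers, together with permutations and nonzero scalings. All of them preserve weight.

Substituting $X=a+\varphi(Y)$ turns $X^q+X$ into $Y$. Hence applying $G^{[m]}$ for all these maps in order takes the coefficients of $g$ to those of the $g_a$. Permutations and scalings are 1-equivalences, so it remains to treat the layers.

**Step 2: make each layer sparse.** Let $u$ be the input of a layer and $u'=G^{[m]}u$ its output. Then also $u=G^{[m]}u'$. If the $(\omega',\omega)$ entry of $G^{[m]}$ is nonzero, then $\omega'$ arises from $\omega$ by replacing some sources with their targets. Either index is determined by the other and the set of coordinates where they differ.

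First consider a layer of (A) or (B) with $k\ge q^2$. Every coordinate where $\omega,\omega'$ differ has weight at least $k$ in one of them. So they differ in at most $2d/k$ coordinates. By (1), these layers together contribute
$$O\Big(m\sum_{k=2^j\ge q^2}\sqrt{q/k}\Big)=O(mq^{-1/2})$$
to $\log K$. They need no linear conditions.

There are $O(\log^2q)$ other layers. Fix one, and let $\sigma(\omega)$ count the coordinates of $\omega$ that are sources. Draw the $m$ coordinates $(c,b)$ independently, with $b$ uniform and $\Pr[c]=(1-\lambda)\lambda^c$, where $\lambda=d/(d+m)$. Every $\omega\in\Delta$ has probability at least
$$q^{-m}(1-\lambda)^m\lambda^d\ge (eq(q+5))^{-m}.$$

Put $\tau=(3/q+m^{-1/2})^{1/2}$. Call $\omega$ *atypical* if $|\sigma(\omega)-\mathbb E\sigma|>\tau m$. By Hoeffding's inequality, the number of atypical indices in $\Delta$ is at most
$$2e^{-2\tau^2m}(eq(q+5))^m\le 2e^{-2\sqrt m}(eq^2)^m.$$

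Require $u$ and $u'$ to vanish at all atypical indices. These are linear conditions on $g$. Under them, the identities $u'=G^{[m]}u$ and $u=G^{[m]}u'$ need only the matrix entries between typical indices. Two indices joined by such an entry differ in exactly $|\sigma(\omega)-\sigma(\omega')|\le2\tau m$ coordinates.

By (1), this layer contributes $O(m\sqrt\tau)=O(m(q^{-1/4}+m^{-1/8}))$ to $\log K$. Summing the conditions and the contributions over all layers proves the lemma. ∎

### 2.2 Evaluating a polynomial from few coefficients

Let $q_i=2^{2^i}$. Suppose that $m$ is large, that $m^3\le q_h\le m^7$, and that $F=\mathbb F_Q$ with $Q=q_H$ and $2^m\le Q\le2^{6m}$. Put $s=m(q_h+4)$ and $N=\dim P(s)=\binom{s+m-1}{m}$. Standard estimates give
$$\frac{(eq_h)^m}{em}\le N\le(e(q_h+5))^m.\tag{2}$$

**Proposition 2.2.** There is a subspace $V\subseteq P(s)$ of codimension at most $e^{-\sqrt m}N$ such that, for $f\in V$:

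**(a)** Each coefficient of $f$ is a fixed linear combination of $2^{O(m)}$ values of $f$ on $F^m$.

**(b)** Each value $f(x)$ is a fixed linear combination of the coefficients in a set $S(x)$. For uniform $x\in F^m$, the set $S(x)$ is $2^{O(m)}$-smooth.

*Proof.* Put $d_i=m(q_i+4)$ and $\mu=2m$. Since $q_i\ge2$,
$$d_{i+1}\le q_i(d_i-\mu).\tag{3}$$

We build a tree of polynomials that depend linearly on $f$. The root is $f$, at level $h$. A node $g\in P(d_{i+1})$ at level $i+1$ has children $g_{a,j}\in P(d_i)$, for $a\in\mathbb F_{q_i}^m$ and $0\le j<d_i$. Here $g_{a,j}$ is the homogeneous part of degree $j$ of $g_a$, formed with $q=q_i$.

The leaves are at level 0. They lie in $P(6m)$, which has dimension at most $2^{7m}$. The *address* of a leaf is the sequence of points $a$ on its path from the root. There are $(q_h/2)^m$ addresses. Each is shared by $M=\prod_{i<h}d_i=2^{O(\log^2m)}$ leaves.

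Define $V$ by imposing the conditions of Lemma 2.1 at every internal node. Level $i+1$ has at most $M(q_h/q_{i+1})^m$ nodes, and $q_i^2=q_{i+1}$. By (2), the number of conditions is at most
$$hM\cdot O(\log^2m)\,e^{-2\sqrt m}(eq_h)^m\le e^{-\sqrt m}N.$$
On $V$, the root coefficients and the leaf coefficients are $K$-equivalent, where
$$\log K=O\Big(m\sum_{i<h}4^i(q_i^{-1/4}+m^{-1/8})\Big)=O(m).$$
Here we used that $\sum_i4^iq_i^{-1/4}$ converges and that $4^h=O(\log^2m)$.

**Proof of (a).** For $v\in F^m$, the value $g_{a,j}(v)$ is the coefficient of $T^j$ in $g(a+\varphi(Tv))$. We may truncate $\varphi$ below degree $s$, which gives a univariate polynomial of degree less than $s^2\le Q$. By interpolation, a value of a child is a combination of $s^2$ values of its parent.

So a value of a leaf is a combination of $s^{2h}=2^{o(m)}$ values of $f$. A leaf coefficient is a combination of at most $2^{7m}$ values of that leaf, because evaluations span the dual of $P(6m)$. Finally, a root coefficient is a combination of $K$ leaf coefficients.

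**Proof of (b).** We first show how jets descend one level.

*Claim.* Let $g$ be a node at level $i+1$, let $q=q_i$, let $a,v\in\mathbb F_q^m$, and let $\theta\in F$. Then $J^\mu_{a+\theta v}g$ is a linear function of the jets $J_v^\mu g_{a+tv,j}$, for $t\in\mathbb F_q$ and $j<d_i$.

It suffices to show that if all the latter jets vanish, then so does the former. Let $I$ be the ideal generated by the linear forms over $\mathbb F_q$ that vanish at $v$. A homogeneous polynomial whose $\mu$-jet at $v$ vanishes lies in $I^\mu$. This is immediate for $v=0$, and otherwise follows by changing coordinates so that $v=(1,0,\dots,0)$. Hence
$$g(a+tv+\varphi(Y))\in I^\mu+(Y)^{d_i}.$$
Substitute $Y=Z^q+Z$ coordinatewise. This maps $I$ into $I$, since $\psi(Z^q+Z)=\psi(Z)^q+\psi(Z)$ for each linear form $\psi$ over $\mathbb F_q$. Therefore
$$g(a+tv+Z)\in I^\mu+(Z)^{d_i}.$$
Now put $Z=(T-t)v+U$. For every multi-index $\alpha$ with $|\alpha|<\mu$, the coefficient of $U^\alpha$ in $g(a+Tv+U)$ is divisible by $(T-t)^{d_i-\mu}$. This holds for all $t\in\mathbb F_q$, and that coefficient has degree less than $d_{i+1}$. By (3) it is zero. Setting $T=\theta$ proves the claim.

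Fix $\theta_i\in\mathbb F_{q_{i+1}}\setminus\mathbb F_{q_i}$. Each $x\in\mathbb F_{q_{i+1}}^m$ is uniquely $a+\theta_iv$ with $a,v\in\mathbb F_{q_i}^m$. If $x$ is uniform, then so is the pair $(a+tv,v)$, for each fixed $t\in\mathbb F_{q_i}$. Starting from $f(x)$ with $x\in F^m$, descend through $i=H-1,\dots,0$:

- If $i>h$, then $q_i\ge s$. Interpolate $f(a+\theta_iv)$ from $f(a+tv)$ for $s$ fixed values $t\in\mathbb F_{q_i}$.
- If $i=h$, then $\mu q_h\ge s$. Use Hermite interpolation from the jets $J^\mu_{a+tv}f$, for $t\in\mathbb F_{q_h}$.
- If $i<h$, use the claim.

This expresses $f(x)$ through the leaves at no more than $s^H=2^{O(\log^2m)}$ addresses. Each of these addresses is uniform when $x$ is uniform.

Let $S(x)$ be the set of root coefficients adjacent, in the equivalence graph, to a coefficient of one of these leaves. Then $|S(x)|\le s^HM2^{7m}K$. A root coefficient is adjacent to leaves at no more than $K$ addresses. So it lies in $S(x)$ with probability at most $s^HK/(q_h/2)^m$, which is at most $2^{O(m)}/N$ by (2). ∎

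### 2.3 The code

**Proposition 2.3.** For every large $n$ there is an explicit binary linear code of length $n$ and rate $1-O(1/\log n)$ that is $2^{O(\sqrt{\log n})}$-smooth. Its decoder runs in time $2^{O(\sqrt{\log n})}$.

*Proof.* Take the polynomials $p\in P(s(Q-1))$ with $J_a^sp\in V$ for every $a\in F^m$. Encode $p$ by all coefficients of all these jets, each as a separate coordinate. The length over $F$ is $Q^mN$.

A nonzero polynomial of degree less than $sQ$ cannot vanish to order $s$ on all of $F^m$ [DKSS13]. So the encoding is injective, and its rate is at least
$$\Big(\frac{s(Q-1)}{Q(s+m)}\Big)^m-e^{-\sqrt m}=1-O(m^{-2}).$$

To recover a coefficient of $f=J_a^sp$, it suffices by Proposition 2.2(a) to recover $2^{O(m)}$ values $f(x)$. Choose independent uniform $y,y'\in F^m$, and fix a set $A$ of $s$ nonzero field elements. Each value $f(x)$ is obtained by the following linear steps.

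1. Interpolate $f(x)$ from the values $f(v)$, where $v=x+\alpha y$ and $\alpha\in A$.
2. The value $f(v)$ is the sum of the first $s$ coefficients of $p(a+Tv)$. By Hermite interpolation, this polynomial is determined by its $s$-jets at the points $t\in F\setminus\{0\}$. Its jet at $t$ is $g(Tv)$, where $g=J^s_{a+tv}p\in V$.
3. Interpolate $g(Tv)$ from the values $g(\beta v)$, for $\beta\in A$. Interpolate each of these from the values $g(\beta v+\beta'y')$, for $\beta'\in A$.
4. Read each of the last values using Proposition 2.2(b).

For fixed $\alpha,t,\beta,\beta'$, the pair $(a+tv,\ \beta v+\beta'y')$ is uniform in $F^m\times F^m$. So the query set is a union of $2^{O(m)}s^3Q$ sets, each $2^{O(m)}$-smooth. Writing field elements in binary gives a $2^{O(m)}$-smooth binary code of length $n_m=Q^mN\log Q$.

Given $n$, put $b=\sqrt{\log n}$. Choose $Q=q_H$ with $b\le\log Q<2b$, and choose $q_h\in[b^3,b^6)$. Let $m$ be the largest integer with $n_m\le n/\log n$. By (2), we have $b/3\le m\le b$ and $n/n_m=2^{O(b)}$. In particular the assumptions of Section 2.2 hold. Take the direct sum of $\lfloor n/n_m\rfloor$ copies and pad with zeros. This multiplies the smoothness parameter by $2^{O(b)}$, and the rate is $1-O(1/\log n)$.

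All defining conditions can be listed in time $\mathrm{poly}(n)$. The decoder lists neighbours in each layer by choosing which coordinates to change. Its other steps are interpolations and substitutions in spaces of dimension $2^{O(m)}$; in the claim, the space is $F[Y]/(I^\mu+(Y)^{d_i})$. So it runs in time $2^{O(m)}$. ∎

## 3. Standard tools and the proof of Theorem 1

From now on all alphabets are $\mathbb F_2$-vector spaces and all codes are $\mathbb F_2$-linear. We reuse the letters of Section 2 with new meanings.

We use the Margulis–Gabber–Galil graphs [HLW06, Section 8]. They are 8-regular multigraphs on any square number of vertices. Their neighbours are computable in polylogarithmic time, and their nontrivial normalized eigenvalues have absolute value at most $5\sqrt2/8$. Powers and bipartite double covers give regular bipartite multigraphs with second singular value at most any given $\lambda$. The degree is $\mathrm{poly}(1/\lambda)$, and we may take it to be a power of 4.

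We pad with zeros to meet divisibility conditions and to make lengths square. In each use this changes rates and error fractions by a factor $1\pm o(1)$.

An injective linear map $E$ is a *$(\rho',\ell')\to(\rho,\ell)$ reduction of locality $D$* if:

- each symbol of $E(x)$ depends on at most $D$ symbols of $x$; and
- any lists $S'$ of size at most $\ell'$ determine lists $S$ of size at most $\ell$, each computed from at most $D$ lists of $S'$, such that $x$ is $\rho$-close to $S$ whenever $E(x)$ is $\rho'$-close to $S'$.

Reductions compose, with rates and localities multiplying.

**Lemma 3.1** ([AEL95]; see also [KMRS17, KRSW18]). Let $C_0:\mathbb F_2^w\to(\mathbb F_2^a)^D$ be a $(\delta,\ell',\ell)$-list-recoverable code. Each of the following is a reduction of locality $D$ with the rate of $C_0$.

**(a)** Encode each symbol by $C_0$. This is a $(\rho\delta,\ell')\to(\rho,\ell)$ reduction.

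**(b)** Put the symbols on the left vertices of a $D$-regular bipartite graph with second singular value at most $\zeta\sqrt\rho$. Encode each symbol by $C_0$, send the pieces along the edges, and bundle them at the right vertices. This is a $(\delta-\zeta,\ell')\to(\rho,\ell)$ reduction.

*Proof.* List-recover each copy of $C_0$. At most a $\rho$ fraction of the copies see more than a $\delta$ fraction of errors. In (a) this is Markov's inequality. In (b) it is Chebyshev's inequality, since the fraction of erroneous neighbours of a random left vertex has variance at most $\zeta^2\rho$. ∎

**Proof of Theorem 1.** We may assume $\varepsilon<1/2$. Take the $t$-smooth code of Proposition 2.3 of length $\lfloor(1-\varepsilon/2)n\rfloor$. By a union bound it is locally correctable from a $1/(3t)$ fraction of errors.

Let $\gamma>0$ be a small constant. Group the bits into symbols and apply Lemma 3.1(b) with a Reed–Solomon code of rate $1-\gamma$ and length $\mathrm{poly}(t)$. This is a $(\gamma/6,1)\to(1/(3t),1)$ reduction. Then apply Lemma 3.1(a) with an explicit binary linear code of rate $1-\gamma$ that corrects a constant fraction of errors in polynomial time, such as a standard concatenated code.

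A bit of the new code depends on $\mathrm{poly}(t)$ bits of the smooth code. We correct each of those through the reductions, taking the majority of $O(\log t)$ trials. The total cost is $2^{O(\sqrt{\log n})}$. For small $\gamma$ the length is between $n/2$ and $n$, and we pad it to $n$. ∎

For list recovery we need two more standard codes. The first is a folded Reed–Solomon code, analysed as in [GW13, KRSW18].

**Lemma 3.2.** Let $\ell$ and $1/\gamma\ge1$ be powers of two. Put $r=8\ell/\gamma$ and $u=2r/\gamma$. Suppose that $u$ divides $w$ and $2^{w/u}>2ub$. There is an explicit linear map $\chi:(\mathbb F_2^w)^b\to(\mathbb F_2^{\gamma w})^b$ such that the code $x\mapsto(x_i,\chi(x)_i)_{i\le b}$ has these properties.

**(a)** For any lists of size at most $\ell$, the codewords whose every symbol lies in the $\mathbb F_2$-span of its list form a space of $\mathbb F_2$-dimension at most $8\ell^2/\gamma$.

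**(b)** The code is $(\gamma/6,\ell,(3\ell/\gamma)^r)$-list-recoverable, in polynomial time for constant $\ell,\gamma$.

*Proof.* Let $\mathbb K=\mathbb F_{2^{w/u}}$. Choose $g\in\mathbb K$ of order at least $2ub$. Fewer than $(2ub)^2$ elements have smaller order, so a direct search finds one.

Evaluate a polynomial $f\in\mathbb K[T]$ of degree less than $ub$ at $(u+2r)b$ consecutive powers of $g$. Group these into $b$ symbols of $u+2r$ consecutive values. Let $x_i$ be the first $u$ values of symbol $i$, and $\chi(x)_i$ the remaining $2r=\gamma u$. Every $x$ comes from exactly one $f$. The relative distance is at least $\gamma/(1+\gamma)\ge\gamma/2$.

Given lists, find polynomials $A_0,\dots,A_{r-1}$ of degree less than $br/2$, not all zero, such that
$$\sum_{k<r}A_k(g^j)\,y_{j+k}=0$$
for every list element $y$ and each of the first $u+r$ exponents $j$ of its symbol. They exist because $br^2/2>\ell b(u+r)$. These equations also hold on the spans of the lists.

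Suppose the symbols of $f$ lie in these spans at all but $\gamma b/6$ positions. Then $\sum_kA_k(T)f(g^kT)$ has at least $(1-\gamma/6)b(u+r)\ge ub+br/2$ roots, so it is zero. Divide the $A_k$ by their largest common power of $T$. The lowest exponent $j$ of a nonzero solution $f$ satisfies $\sum_kA_k(0)g^{kj}=0$, which leaves fewer than $r$ possibilities for $j$. Hence the solutions form a $\mathbb K$-space $W$ of dimension less than $r$.

Some set of at most $r$ positions determines every element of $W$. This gives (a).

For (b), fix a close codeword and choose $r$ random positions in turn. At each step, with probability at least $\gamma/3$, the codeword agrees with its list there and the subspace of $W$ vanishing at the chosen positions shrinks, unless it is already zero. So the codeword is determined by list entries at the chosen positions with probability at least $(\gamma/3)^r$. Each choice of positions determines at most $\ell^r$ codewords in this way. This gives the bound, and trying all choices gives the algorithm. ∎

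**Lemma 3.3.** Let $\delta+\gamma<1$ and $a\ge2\log(4\ell)/\gamma$. For every $b$ there is a linear code in $(\mathbb F_2^a)^b$ of rate at least $1-\delta-\gamma$ that is $(\delta,\ell,2^{2\ell/\gamma})$-list-recoverable.

*Proof.* Choose $\lfloor(\delta+\gamma)ab\rfloor$ random binary parity checks. There are at most $2^{a\ell b}$ sequences of nonempty lists, and each has at most $(2\ell)^b2^{\delta ab}$ close words. So the probability that some sequence has $k$ linearly independent close codewords is at most $2^{a\ell b-k\gamma ab/2}$. This is less than 1 for $k>2\ell/\gamma$. ∎

## 4. Determining most symbols from a constant number

This section is linear algebra over $\mathbb F_2$. Fix $\ell$.

A *block system* is a finite set $X$ with a family of subsets $B$, called blocks, each labelled by a bound $L_B$. An *instance* assigns:

- to each $i\in X$, a space $V_i$ of dimension at most $\ell$;
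- to each block $B$, a subspace $U_B\subseteq\prod_{i\in B}V_i$ of dimension at most $L_B$.

For $R\subseteq X$ let
$$\mathrm{Sol}(R)=\Big\{z\in\prod_{i\in X}V_i:\ z|_B\in U_B\text{ for all blocks }B\subseteq R\Big\}.$$
We say that $H$ *determines $y$ via $R$* if every $z\in\mathrm{Sol}(R)$ that vanishes on $H$ has $z_y=0$. In that case there is a linear map $\Phi_y:\prod_{i\in H}V_i\to V_y$ with $z_y=\Phi_y(z|_H)$ on $\mathrm{Sol}(R)$. This identity remains true if $R$ is enlarged.

A *$(k,T,\eta)$-scheme* consists of a random seed $\sigma$, a *hub* $H_\sigma$ of at most $k$ points, and *regions* $R_\sigma(y)\supseteq H_\sigma\cup\{y\}$ for $y\in X$. None of these depends on the instance. For uniform $y$ independent of $\sigma$, we require:

1. $R_\sigma(y)$ is $T$-smooth.
2. For every instance, $H_\sigma$ determines $y$ via $R_\sigma(y)$ with probability at least $1-\eta$.

### 4.1 Two lemmas about subspaces

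**Lemma 4.1.** Let $W_0,\dots,W_k$ be independent, identically distributed subspaces of a space of dimension at most $r$. Each of the events
$$W_1\cap\dots\cap W_k\not\subseteq W_0,\qquad W_0\not\subseteq W_1+\dots+W_k$$
has probability at most $r/(k+1)$.

*Proof.* Some subfamily of at most $r$ of the $k+1$ spaces has the same intersection as the whole family. So there are at most $r$ indices whose removal changes the intersection. Now use symmetry. The same argument applies to sums. ∎

Call a regular bipartite multigraph *$(p,L,r,\xi)$-compressing* if the following holds. Whenever each vertex $u$ is assigned a subspace $A_u\subseteq\mathbb F_2^p$ of dimension at most $L$, there is a subspace $S$ of dimension at most $r$ with $A_u\cap A_v\subseteq S$ for all but a $\xi$ fraction of the edges $uv$.

**Lemma 4.2.**

**(a)** A graph with second singular value $\lambda\le\xi2^{-L-1}$ is $(p,L,2^{2L+1}/\xi,\xi)$-compressing for every $p$.

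**(b)** If $D\ge5pL/\xi$, then for every $\nu$ there is a $D$-regular graph on $\nu+\nu$ vertices that is $(p,L,L\lceil8L/\xi\rceil,\xi)$-compressing.

*Proof.* (a) For a vector $\psi$, let $a_\psi$ and $b_\psi$ be the fractions of left and right vertices whose spaces contain it. Both $\sum a_\psi$ and $\sum b_\psi$ are at most $2^L$. Let $S$ be spanned by the vectors with $a_\psi\ge\xi2^{-L-1}$. There are at most $2^{2L+1}/\xi$ of them. By the expander mixing lemma and Cauchy–Schwarz, the fraction of bad edges is at most
$$\sum_{\psi\notin S}\big(a_\psi b_\psi+\lambda\sqrt{a_\psi b_\psi}\big)\le\xi/2+\lambda2^L\le\xi.$$

(b) Fix an assignment. Let $S$ be the sum of $A_u$ over $\lceil8L/\xi\rceil$ random left vertices. For each right vertex $v$, apply Lemma 4.1 to the subspaces $A_u\cap A_v$ of $A_v$. It follows that, for some choice of $S$, at most a $\xi/8$ fraction of *all* pairs $(u,v)$ are bad. Fix this $S$.

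Let $Z$ count the bad pairs in a random perfect matching. Since $\nu(\nu-1)\cdots(\nu-j+1)\ge(\nu/e)^j$ for $j\le\nu$,
$$\mathbb E\,2^Z=\sum_j\mathbb E\binom Zj\le\sum_j\frac{(e\xi\nu/8)^j}{j!}\le2^{\xi\nu/2}.$$
So a union of $D$ independent matchings has more than $\xi\nu D$ bad edges with probability at most $2^{-\xi\nu D/2}$. There are at most $2^{2\nu pL}$ assignments, and a union bound finishes the proof. ∎

### 4.2 Squaring and compressing

**Lemma 4.3 (squaring).** Suppose $X$ has a $(k,T,\eta)$-scheme, and put $k'=\lceil\ell k/\xi\rceil$. Give $X\times X$ a copy of the block system in every row and every column. Then $X\times X$ has a $(kk',\,3k'T,\,2\eta+\xi)$-scheme.

*Proof.* The new seed is $\sigma$ together with independent uniform points $a_1,\dots,a_{k'}\in X$. Write $A=\{a_1,\dots,a_{k'}\}$, $H=H_\sigma$ and $R=R_\sigma$. The new hub is $A\times H$. The region of $(x,y)$ is
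$$\big(A\times R(y)\big)\ \cup\bigcup_{a\in A\cup\{x\}}R(a)\times\{y\}.$$
This is a union of $2k'+1$ sets, each $T$-smooth in $X\times X$.

Call $(x,y)$ *good* if it is determined both by $\{x\}\times H$ via $\{x\}\times R(y)$, and by $H\times\{y\}$ via $R(x)\times\{y\}$. A random point is good with probability at least $1-2\eta$.

Fix $\sigma$ and $y$. Let $W=\prod_{i\in H}V_{(i,y)}$, which has dimension at most $\ell k$. For good $(a,y)$, let $W_a\subseteq W$ be the kernel of the map that computes $z_{(a,y)}$ from $z|_{H\times\{y\}}$. For other $a$, put $W_a=W$. By Lemma 4.1, $\bigcap_tW_{a_t}\subseteq W_x$ except with probability $\xi$.

Suppose this inclusion holds and $(x,y)$ is good. Let $z$ be a solution on the new region that vanishes on $A\times H$. The first condition in the definition of good gives $z_{(a_t,y)}=0$ whenever $(a_t,y)$ is good. So $z|_{H\times\{y\}}$ lies in every $W_{a_t}$, and hence in $W_x$. Thus $z_{(x,y)}=0$. ∎

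**Lemma 4.4 (compressing).** Suppose $X$ has a $(k,T,\eta)$-scheme, and $X$ is the edge set of a $D$-regular $(\ell k,L,r,\xi)$-compressing graph. For each vertex $u$, add the set $B_u$ of its edges as a block with bound $L$. Put $k'=\lceil\ell k/\xi\rceil$ and $k''=\lceil r/\xi\rceil$. The new system has a
$$\big(k'',\ (1+k''+k'D)T,\ \eta+4\xi\big)\text{-scheme}.$$

*Proof.* Add to the seed independent uniform vertices $u_1,\dots,u_{k'}$ and edges $y_1,\dots,y_{k''}$. The new hub is $\{y_1,\dots,y_{k''}\}$. The new region of $y$ is the union of the $R_\sigma(y')$ over
$$y'\in\{y,y_1,\dots,y_{k''}\}\cup B_{u_1}\cup\dots\cup B_{u_{k'}}.$$
A uniform edge at a uniform vertex is uniform, which gives the stated smoothness.

Fix the instance and $\sigma$. Let $G$ be the set of edges $y$ that $H=H_\sigma$ determines via $R_\sigma(y)$. Fix the corresponding maps $\Phi_y$ on $W=\prod_{i\in H}V_i$. For a vertex $u$, put
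$$W_u=\{\alpha\in W:\ (\Phi_y\alpha)_{y\in B_u\cap G}\text{ extends to an element of }U_{B_u}\}.$$
Let $W'=\bigcap_tW_{u_t}$. Every solution $z$ on the new region has $z|_H\in W'$.

Call $u$ *settled* if $W'\subseteq W_u$. By Lemma 4.1, the expected fraction of unsettled vertices is at most $\xi$. So the expected fraction of edges with an unsettled endpoint is at most $2\xi$.

For settled $u$, let $A_u\subseteq(W')^*$ be spanned by the coordinate functionals of the maps $\Phi_y|_{W'}$, for $y\in B_u\cap G$. Together these maps send $W'$ into a projection of $U_{B_u}$, so $\dim A_u\le L$. For unsettled $u$, put $A_u=0$. Let $S\subseteq(W')^*$, of dimension at most $r$, be given by the compressing property.

Let $G'$ consist of the edges $uv\in G$ with both endpoints settled and $A_u\cap A_v\subseteq S$. Averaged over $\sigma$ and the $u_t$, its density is at least $1-\eta-3\xi$. For $y=uv\in G'$, the coordinates of $\Phi_y|_{W'}$ lie in $A_u\cap A_v$. So this map factors through $W'/S^\perp$, which has dimension at most $r$.

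Apply Lemma 4.1 in this quotient, assigning the kernel of $\Phi_y$ to each $y\in G'$ and the whole space to every other edge. Except with probability $\xi$, the intersection of the spaces of $y_1,\dots,y_{k''}$ lies in the space of $y$. If also $y\in G'$, then every solution that vanishes on the new hub vanishes at $y$. ∎

### 4.3 Iteration

Fix constants $\ell,\gamma,\eta$, with $\ell$ and $1/\gamma$ powers of two. Lemma 3.2(a) lets us enforce the bound $L_B=8\ell^2/\gamma_B$ on a block by adding redundancy $\gamma_B$. Call $\gamma_B$ the *cost* of the block.

**Proposition 4.5.** There are arbitrarily large block systems $X$ with an $(O(1),T,\eta)$-scheme and the following properties. All blocks have size at most $T$. All costs are powers of $1/2$ and are at least $1/\mathrm{poly}(T)$. The blocks containing any one point have total cost at most $2\gamma$. Moreover, we can have either

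**(a)** $T=2^{O(\sqrt{\log|X|})}$, with blocks, hubs and regions computable in time $\mathrm{poly}(T)$; or

**(b)** $T=(\log|X|)^{O(\log\log|X|)}$.

*Proof.* Let $m=2^h$ and $\xi=\eta/(12m)$. For $0\le j\le h$, put
$$\gamma_j=\gamma\,2^{-(h-j)-\lceil j/2\rceil-3},\qquad L_j=8\ell^2/\gamma_j=O(m2^{-j/2}).$$

Start with a set $X_0$ whose size is a power of 4, chosen below. Its only block is $X_0$ itself, with bound $L_0$. Take $k_0=\lceil L_0/\xi\rceil$ random points as the hub, and $X_0$ as every region. By Lemma 4.1 this is a $(k_0,|X_0|,\xi)$-scheme.

For $j=1,\dots,h$, form $X_j=X_{j-1}^2$ by Lemma 4.3. Then apply Lemma 4.4 with bound $L_j$ and a graph of degree $D_j$. The resulting parameters satisfy
$$\eta_j\le2\eta_{j-1}+5\xi,\qquad T_j\le T_{j-1}\cdot\mathrm{poly}(k_{j-1},k_j,D_j,m).$$
So $\eta_h\le6m\xi=\eta/2$. With either part of Lemma 4.2, the hub size $k_j$ depends only on $L_j$ and $\xi$, and not on $k_{j-1}$.

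Finally apply Lemma 4.4 once more to $X=X_h$. Use blocks of cost $\gamma$, the parameter $\eta/8$ in place of $\xi$, and a constant-degree graph from Lemma 4.2(a). The hub now has constant size, and the failure probability is at most $\eta$. This step multiplies $T_h$ by $O(k_h)$.

A point of $X$ lies in at most $2\cdot2^{h-j}$ blocks created at stage $j$. Their total cost over all stages is at most
$$\frac\gamma4\sum_{j\ge0}2^{-\lceil j/2\rceil}\le\gamma.$$
The last step adds two blocks of cost $\gamma$. Running the whole construction with $\gamma/2$ in place of $\gamma$ therefore gives total cost at most $2\gamma$.

For (a), use the explicit expanders in Lemma 4.2(a). Then $k_j,D_j\le2^{O(L_j)}\mathrm{poly}(m)$. Take $|X_0|=2^{\Theta(m)}$, at least as large as all the degrees. Each $|X_j|/D_j$ is then a power of 4, so the graphs exist. Since $\sum_jL_j=O(m)$, we get $T=2^{O(m)}m^{O(h)}=2^{O(m)}$, while $\log|X|=\Theta(m^2)$.

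For (b), use Lemma 4.2(b) at stages $1,\dots,h$, with degrees that are powers of 4. Then $k_j,D_j\le\mathrm{poly}(m)$. Take $|X_0|=\mathrm{poly}(m)$, at least as large as $m$ and all the degrees. Now $T=m^{O(\log m)}$ and $\log|X|\ge m$. ∎

## 5. Proofs of Theorems 2 and 3

We first construct codes at capacity that recover most of the message.

**Proposition 5.1.** Fix $R,\varepsilon,\delta>0$ with $R+\varepsilon<1$, and fix $\ell$. For infinitely many $n$ there is a linear map $E:\mathbb F_2^n\to\Sigma^N$ of rate at least $R$, with $|\Sigma|=O(1)$ and the following properties.

1. Each symbol of $E(x)$ depends on at most $T^*$ bits of $x$.
2. Given lists of size at most $\ell$, a randomized algorithm reads at most $T^*$ lists and outputs $O(1)$ deterministic oracle procedures. Each procedure computes a string in $\mathbb F_2^n$, reading at most $T^*$ lists per bit.
3. For each $x$ such that $E(x)$ is $(1-R-\varepsilon)$-close to the lists, with probability at least $1/2$ one of these strings is $\delta$-close to $x$.

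Such maps exist with $T^*=(\log n)^{O(\log\log n)}$. They can be made explicit with $T^*=2^{O(\sqrt{\log n})}$ and decoding time $\mathrm{poly}(T^*)$.

*Proof.* Let $\gamma$ be a small constant power of $1/2$, and let $\eta=\delta/4$. Let $\ell_0$ be a constant power of two, chosen below.

**A high-rate code for very few errors.** Take the system of Proposition 4.5, with $\ell_0$ in place of $\ell$. Let $w=\mathrm{poly}(T)$ be a sufficiently large power of two, and put $n=w|X|$. For each block $B$, let $\chi_B$ be the map of Lemma 3.2 with parameters $\ell_0,\gamma_B$. Encode $x\in(\mathbb F_2^w)^X$ by
$$Z(x)_i=\big(x_i,\ (\chi_B(x|_B)_i)_{B\ni i}\big).$$
The rate is at least $1/(1+2\gamma)$, and each symbol depends on $\mathrm{poly}(T)$ bits of $x$.

Nonempty lists $S_i$ of size at most $\ell_0$ define an instance. Let $V_i$ be the span of the first components of $S_i$. Let $U_B$ consist of the $z\in(\mathbb F_2^w)^B$ such that, for all $i\in B$, the pair $(z_i,\chi_B(z)_i)$ lies in the span of the corresponding projection of $S_i$. Lemma 3.2(a) gives $\dim U_B\le L_B$.

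The decoder samples $\sigma$. It outputs one procedure for each way $\alpha$ of choosing a first component from every list on $H_\sigma$. There are $O(1)$ such choices. On input $y$, the procedure reads the lists on $R_\sigma(y)$ and solves a linear system. If the solutions $z\in\mathrm{Sol}(R_\sigma(y))$ with $z|_{H_\sigma}=\alpha$ give a unique value of $z_y$, it outputs that value. Otherwise it outputs 0.

Suppose $Z(x)$ is $(\eta/T)$-close to the lists. With probability at least $1-2\eta$ over $\sigma$ and $y$, the region contains no error and the hub determines $y$. In that event $x|_{R_\sigma(y)}$, extended by zeros, is a solution. So the procedure for $\alpha=x|_{H_\sigma}$ is in the output and returns $x_y$. By Markov's inequality, with probability at least $1/2$ over $\sigma$, this procedure is correct on all but a $4\eta=\delta$ fraction of the positions.

**Reaching capacity over a constant alphabet.** Apply the following reductions to $Z(x)$, in order.

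1. Apply Lemma 3.1(b) with the code of Lemma 3.2, $\rho=\eta/T$ and $\zeta=\gamma/12$. The degree is $D=\mathrm{poly}(T)$. It does not depend on $w$, so we may assume $w\ge D^2$; the symbols are then long enough to cut into $D$ pieces. The tolerated error fraction becomes $\gamma/12$.
2. Apply Lemma 3.1(a) twice with the code of Lemma 3.2. This reduces the symbol length to $\Theta(\log w)$ and then to $\Theta(\log\log w)$.
3. Apply Lemma 3.1(a) with a code from Lemma 3.3 of radius $\gamma$ and rate at least $1-2\gamma$. Its symbols have a constant number $a$ of bits. The tolerated error fraction is now $\Omega(\gamma^4)$, independently of $a$.
4. Apply Lemma 3.1(b) with $\zeta=\varepsilon/2$ and constant degree. Use a code from Lemma 3.3 of radius $1-R-\varepsilon/2$ and rate at least $R+\varepsilon/2-\gamma$. Choose its symbols large enough, and let $a$ be its message length.

The output list size of each inner code depends only on $\gamma$ and its input list size. Starting from $\ell$ at step 4 and working backwards, rounding up to powers of two, therefore determines the constant $\ell_0$.

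The composed map $E$ tolerates a $1-R-\varepsilon$ fraction of errors. Its rate is at least $(R+\varepsilon/2-\gamma)(1-O(\gamma))\ge R$. The localities multiply to $T^*=\mathrm{poly}(T)$.

The two bounds on $T^*$ come from the two cases of Proposition 4.5. In case (a), the codes of steps 3 and 4 are found by exhaustive search in time $2^{O((\log\log w)^2)}\le\mathrm{poly}(T)$, and all other components are explicit. ∎

**Proof of Theorems 2 and 3.** Let $C$ be a binary linear code of rate at least $1-\varepsilon/2$, locally correctable from a constant fraction $\delta$ of errors with $t$ queries. Take $E$ from Proposition 5.1, with $R+\varepsilon/2$ and $\varepsilon/2$ in place of $R$ and $\varepsilon$, and with this $\delta$. The code $E(C)$ has rate at least $R$. Its length is proportional to that of $C$.

Run the algorithm of Proposition 5.1, and let $L_0=O(1)$ bound the number of strings it describes. By local correctability, a string is $\delta$-close to at most one codeword of $C$. Each $c\in C$ with $E(c)$ being $(1-R-\varepsilon)$-close to the lists is approximated with probability at least $1/2$. So there are at most $2L_0$ such codewords. A constant number of independent runs approximates all of them with probability at least $2/3$.

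For each string obtained, output the following procedure. To compute a symbol of $E(c)$, recover the at most $T^*$ bits of $c$ on which it depends. Recover each bit by running the local corrector of $C$ on the string $O(\log T^*)$ times and taking the majority. If the string is $\delta$-close to $c$, the procedure is correct with probability at least $2/3$ on every input. It makes $t\cdot\mathrm{poly}(T^*)$ queries.

Taking $C$ from Theorem 1 and the explicit map $E$ proves Theorem 2. Taking the map with $T^*=(\log n)^{O(\log\log n)}$ proves Theorem 3. ∎
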